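\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{COR}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Linear Bound for the Eccentricity]
{Transversely Projective Foliations on Surfaces: a Linear Bound for the
Eccentricity and for the Degree of Invariant Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loray and Pereira asked whether the eccentricity of a singular transversely
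projective foliation of the plane is bounded in terms of its degree. We prove a
linear bound for every such foliation which is not transversely affine. The total
degree of the invariant algebraic curves is linearly bounded too, which solves the
Poincar\'e Problem for this class. The main ingredient is an inequality for curves
in arithmetic quotients of polydisks, with a constant independent of the dimension
and of the number field.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Singular Transversely Projective Foliations}
Let $\F$ be a singular holomorphic foliation on a smooth complex projective surface
$X$. Following \cite{LP}, a {\bf singular transversely projective structure} for $\F$
is a triple $\cP=(P,\mathcal H,\sigma)$ consisting of a $\PP^1$-bundle $P\to X$, a
codimension one foliation $\mathcal H$ on $P$ transverse to the general fiber, and a
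rational section $\sigma$ such that $\F=\sigma^*\mathcal H$. The foliation is
{\bf transversely affine} if it is defined by a rational $1$-form $\alpha$ with
$d\alpha=\alpha\wedge\beta$ for some closed rational $1$-form $\beta$.

By Singer \cite{Singer} and Casale \cite{Casale}, the transversely affine foliations
are those with a Liouvillian first integral, and the transversely projective ones are
those whose Galois groupoid is not maximal. We are concerned with the foliations of
the second class which are not in the first. They can be integrated by linear
differential equations but not by quadratures. General Riccati foliations and
Hilbert modular foliations are examples.

Loray and Pereira \cite{LP} proved that every structure has a unique {\bf normal
form}. Among the birational models in which $\sigma$ is transverse to $\mathcal H$
outside a finite set, it is the one with the smallest polar divisor $(\cP)_\infty$.
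On $\PP^2$ they defined the {\bf eccentricity} of a normal form as minus the
self-intersection of $\sigma$ over a general line, and showed that
\begin{equation}\label{E:ecc}
\ecc(\cP)=\deg(\cP)_\infty-(\deg\F+2).
\end{equation}

\subsection{A Bound for the Eccentricity}
They asked whether $\ecc(\cP)$ is bounded by a function of $\deg\F$, and pointed out
the relevance of this question to the Poincar\'e Problem of bounding the degree of
invariant curves \cite[\S1.3]{LP}. Our main result answers it.

\begin{THM}\label{T:plane}
Let $\F$ be a singular transversely projective foliation of degree $d$ on $\PP^2$
which is not transversely affine, and let $\cP$ be its structure in normal form. Then
\[
\deg(\cP)_\infty\le 199\,d-202\qquad\text{and}\qquad \ecc(\cP)\le 198\,d-204 .
\]
Moreover, the sum of the degrees of all the irreducible $\F$-invariant algebraic
curves is at most $199\,d-202$.
\end{THM}

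Nothing is assumed about the singularities of $\F$, and $\cP$ may have irregular
poles. We do not claim that the constants are optimal, but the order of growth is
(Example \ref{Ex:linear}). The hypothesis cannot be dropped: in degree four there are
transversely affine foliations without rational first integral which carry structures
of arbitrarily large eccentricity (Example \ref{Ex:legendre}). We do not discuss
whether a transversely affine foliation always carries \emph{some} structure of
bounded eccentricity.

The classical bounds for invariant curves, due to Cerveau--Lins Neto \cite{CL} and
Carnicer \cite{Carnicer}, restrict the singularities, and there is no bound valid for
all foliations of a given degree \cite{LN,MO}. The work closest to ours is that of
Cousin, Lins Neto and Pereira \cite{CLP} on transversely affine foliations without
rational first integral. They find one invariant curve of degree at most $12(d-1)$,
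and bound the polar divisor of an affine structure in terms of $d$ and of data from
the reduction of singularities. For foliations with a rational first integral, Pereira
and Svaldi \cite{PS} give bounds which involve the genus of the leaves.

\subsection{Arbitrary Projective Surfaces}
Write $K_\F$ and $N_\F$ for the canonical and normal bundles of $\F$. In
\S\ref{S:conductor} we define the {\bf conductor} $\Delta$. It is a divisor which
satisfies $\Delta\ge(\cP)_\infty$ and whose support is the union of all the invariant
algebraic curves.

\begin{THM}\label{T:surface}
Let $\F$ be a singular transversely projective foliation on a smooth projective
surface, and suppose that it is not transversely affine.
\begin{enumerate}
\item If $\F$ is the pull-back of a Riccati foliation by a rational map, then
$6K_\F-\Delta$ is pseudo-effective.
\item Otherwise $15K_\F-\Delta$ or $200K_\F-N_\F-\Delta$ is pseudo-effective.
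\end{enumerate}
\end{THM}

The first item develops an idea of \cite{CLP}: one looks for sections of $K_\F$ which
vanish on invariant curves. In the second case, by Corlette--Simpson \cite{CS} and
Loray--Pereira--Touzet \cite{LPT}, the monodromy comes from an arithmetic quotient of
a polydisk. There the same idea says nothing about curves with parabolic monodromy,
and little about curves with monodromy of large finite order. Nor is there any a
priori control on the dimension of the polydisk or on the number field.

\subsection{Curves in Quotients of Polydisks}
Let $\HH$ be the upper half-plane. An {\bf arithmetic system} on a connected complex
manifold $U$ consists of a totally real number field $K$ and of the following data.
\begin{itemize}
\item For each embedding $\tau:K\to\R$, a representation $\rho_\tau$ of $\pi_1(U)$ in
$\PSU(2)$ or in $\PSL(2,\R)$. Any two of them become conjugate in $\PSL(2,\C)$ after
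applying a field automorphism of $\C$. For each $g\in\pi_1(U)$ there is an algebraic
integer $t_g\in K$ with $\tr^2\rho_\tau(g)=\tau(t_g)$ for all $\tau$.
\item For each of the representations $\rho_1,\dots,\rho_n$ with values in
$\PSL(2,\R)$, a non-constant $\rho_j$-equivariant holomorphic map
$z_j:\widetilde U\to\HH$. We require $n\ge1$.
\end{itemize}

\begin{THM}\label{T:curve}
Let $B$ be a compact Riemann surface and $\Sigma\subset B$ a set of $k$ points.
Given an arithmetic system on $B\setminus\Sigma$, let $r_j$ be the number of critical
points of $z_j$ in $B\setminus\Sigma$, counted with multiplicity, and set
$b_j=\deg K_B+k-r_j$. Then $b_j>0$ and
\[
k\le 10\sqrt2\;(b_1b_2\cdots b_n)^{1/n}.
\]
\end{THM}

For a semistable elliptic surface, the number of singular fibers is at most the degree
$6b_1$ of the discriminant. Theorem \ref{T:curve} replaces this fact when no
discriminant is available.

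Its proof is inspired by the volume estimates of Hwang and To \cite{HT}, and by their
use, together with Shimizu's lemma \cite{Shimizu}, by Bakker and Tsimerman \cite{BT} at
the cusps of Hilbert modular varieties. We need three further features. The inequality
involves the geometric mean of the $b_j$, it covers elliptic points of all orders, and
it allows any number of compact factors. The last point rests on Lemma \ref{L:gap}, an
elementary estimate in the spirit of Breuillard's height gap theorem \cite{Breuillard}.

\subsection{Effective Integration and Finiteness}
Ch\`eze and Combot \cite{CC} gave an algorithm which searches for a transversely
projective structure up to a degree supplied by the user. The first corollary tells how
far one has to search outside the Liouvillian case. Its second assertion is the
analogue of a statement conjectured in \cite{PS} for rational first integrals.

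\begin{COR}\label{C:effective}
Let $\F$ be as in Theorem \ref{T:plane}, and write it as $dy/dx=v(x,y)$ in general
affine coordinates. Then the equation
\begin{equation}\label{E:schwarz}
q_x+v\,q_y+2v_y\,q+v_{yyy}=0
\end{equation}
has a rational solution $q$ of degree less than $400\,d$. Every foliation in the Zariski
closure of the set of such foliations of degree $d$ is transversely projective.
\end{COR}

\begin{COR}\label{C:finite}
Fix $d$. Up to conjugation, only finitely many subgroups of $\PSL(2,\C)$ are monodromy
groups of transversely projective foliations of degree $d$ on $\PP^2$ which are neither
transversely affine nor pull-backs of Riccati foliations. In particular, only finitely
many trace fields occur.
\end{COR}

\section{Generalities}

\subsection{A local description}
On a Zariski open set a structure is given by
\[
dz+\alpha+\beta z+\gamma z^2=0,\qquad \sigma=\{z=0\},
\]
where $\alpha,\beta,\gamma$ are rational $1$-forms and $\alpha$ defines $\F$. Equivalent
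triples differ by a change $z\mapsto fz/(1+gz)$.

Near a regular point of $\F$, choose a coordinate $x$ with $\F=\{dx=0\}$. A unique
meromorphic change of the above kind brings the triple to $(dx,0,\frac12q(x)dx)$, with
$q$ meromorphic. The {\bf developing maps} are the functions $h(x)$ whose Schwarzian
derivative is $q$. Conversely, meromorphic functions $q$ given outside a finite subset of
$X$, and transforming as Schwarzian derivatives, define a structure, by Levi's extension
theorem and GAGA.

For an irreducible curve $E$, let $o(E)\ge0$ be the order of the pole of $q$ at a general
point of $E$. Since $q$ depends only on $x$, we have $o(E)=0$ unless $E$ is invariant. By
Fuchs' criterion, the structure has {\bf regular singularities} if and only if $o(E)\le2$
for all $E$.

From now until the end of \S\ref{S:proofs}, the foliation $\F$ is transversely projective
and not transversely affine. The following facts are well known \cite{Casale,Scardua}.

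\begin{lemma}\label{L:basic}
The foliation $\F$ has no rational first integral and has finitely many invariant
algebraic curves. Its structure is unique up to birational equivalence, and the
differential Galois group of $(P,\mathcal H)$ is $\PSL(2,\C)$.
\end{lemma}
\begin{proof}
By Singer's theorem $\F$ has no Liouvillian first integral. In particular it has no
rational one, and the finiteness follows from \cite{Jouanolou}. Two distinct structures
$q_1,q_2$ would give a closed rational form $\sqrt{q_1-q_2}\,dx$ on a covering of degree
at most two, hence a Liouvillian first integral. Finally, a proper algebraic subgroup of
$\PSL(2,\C)$ is virtually solvable, so a smaller Galois group would make the developing
maps Liouvillian.
\end{proof}

\subsection{The conductor}\label{S:conductor}
We define
\[
\Delta=\sum_{E\ \text{invariant}}\max\bigl(1,\lceil o(E)/2\rceil\bigr)\,E .
\]

\begin{lemma}\label{L:normal}
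If $\cP$ is in normal form then $(\cP)_\infty\le\Delta$.
\end{lemma}
\begin{proof}
Let $E$ be an irreducible curve, let $x$ be a rational function vanishing to order one on
it, and put $l=\lceil o(E)/2\rceil$. Choose a rational triple in which, at a general point
of $E$, the form $\alpha$ is holomorphic and non-zero and $\beta$ is holomorphic. It
differs there from the local triple above by a holomorphic change of $z$, so $\gamma$ has
a pole of order $o(E)$. Replacing $z$ by $x^lz$ gives
\[
\Bigl(x^{-l}\alpha,\ \beta+l\frac{dx}{x},\ x^l\gamma\Bigr).
\]
This triple has a pole of order $l$, and $\{z=0\}$ is transverse to $\mathcal H$ over the
general point of $E$.

A single rational triple already has these properties along all but finitely many
curves. Prescribing the above trivializations along the remaining curves defines a
reflexive sheaf of rank two, which is locally free because $X$ is a smooth surface. We
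obtain a model in which $\sigma$ is transverse to $\mathcal H$ outside a finite set and
the polar divisor is at most $\Delta$. The normal form is minimal among such models.
\end{proof}

\subsection{The structure theorem}\label{S:structure}
A polydisk Shimura modular orbifold is a quasi-projective orbifold $\HH^N/\Lambda$. Here
$\Lambda$ is the projective unitary group of a skew-Hermitian form on a lattice of rank
two over the integers of a totally imaginary quadratic extension of a totally real field
$L$. Each embedding of $L$ gives a tautological representation of $\Lambda$ in $\PSU(2)$
or in $\PSL(2,\R)$, and the $N$ representations of the second kind define the action on
$\HH^N$. The tautological representations are Galois conjugate to each other, and the
squares of their traces are the images of integers of $L$.

We will use the following result of \cite[Theorem D and Corollary B]{LPT}, which builds
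on \cite{CS}.

\begin{thm}\label{T:LPT}
{\rm(a)} A transversely projective foliation on a projective manifold $X$ satisfies at
least one of the following assertions.
\begin{enumerate}
\item Its pull-back by some generically finite morphism is defined by a closed rational
$1$-form.
\item It is the pull-back of a Riccati foliation on a ruled surface by a rational map.
\item Its structure has regular singularities, and its monodromy is, up to a field
automorphism of $\C$, the pull-back of a tautological representation by an algebraic map
from a Zariski open subset of $X$ to a polydisk Shimura modular orbifold.
\end{enumerate}
{\rm(b)} A Zariski dense representation of the fundamental group of a quasi-projective
manifold in $\mathrm{SL}(2,\C)$ factors projectively through a map to an orbifold curve,
or is a pull-back of a tautological representation as in {\rm(3)}.
\end{thm}

Case (1) gives a Liouvillian first integral, so it does not occur for $\F$.

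\section{Pull-backs of Riccati Foliations}\label{S:riccati}

Suppose that $\F=\phi^*\mathcal R$, where $\mathcal R$ is a Riccati foliation on a ruled
surface $S\to C$. By Lemma \ref{L:basic} the map $\phi$ is dominant, the structure of $\F$
is induced by $\mathcal R$, and the Galois group of $\mathcal R$ is $\PSL(2,\C)$. Let
$f:X\dashrightarrow C$ be the composite map. The Riccati equation has no algebraic
solution, so every $\F$-invariant curve lies in a fiber of $f$.

\subsection{Weights on the base}
We refer to \cite{vdPS} for the local theory of linear differential equations. At a point
$c\in C$ the equation is either regular singular, with projective local monodromy of order
$m\in\{1,2,\dots,\infty\}$, or irregular with slope $s\in\frac12\mathbb Z_{>0}$. Set
\[
w_c=\min(5,\,6-6/m)\ \text{ in the first case},\qquad w_c=6+4s\ \text{ in the second}.
\]
Non-singular points and apparent singularities have weight zero.

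\begin{lemma}\label{L:weights}
We have $6\deg K_C+\sum_cw_c\ge0$.
\end{lemma}
\begin{proof}
Otherwise $C=\PP^1$ and $\sum w_c<12$. If all singularities are regular, then either at
most two of them have $m>1$, or there are three of these, with orders $(2,2,m)$,
$(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. The monodromy is then cyclic, dihedral or finite. This
is impossible, since it is Zariski dense in the Galois group.

If there is an irregular point, then it has $s=1$ and all other weights vanish, or it has
$s=1/2$ and there is at most one other non-zero weight, at a point of order two. A double
covering of $\PP^1$ reduces the second case to the first. In the first case the monodromy
around the irregular point is trivial. It is also the product of a diagonal matrix and of
two unipotent Stokes matrices, one upper and one lower triangular. Both Stokes matrices
are therefore trivial. By Ramis' density theorem the Galois group is diagonal, which is
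again a contradiction.
\end{proof}

\subsection{The tangency divisor: Proof of Theorem \ref{T:surface}(1)}
Since $f$ is not a first integral, the composition $f^*K_C\to\Omega^1_X\to K_\F$ is
non-zero. Let $T$ be its divisor of zeros, so that $K_\F=f^*K_C+T$. We claim that
\begin{equation}\label{E:T}
6T-\Delta\ \ge\ \sum_cw_c\,f^*c .
\end{equation}

It suffices to compare the coefficients along a component $E$ of some $f^*c$. Let $\mu$,
$t_E$ and $\delta_E$ be its multiplicities in $f^*c$, $T$ and $\Delta$. If $t$ is a
coordinate at $c$ and the vector field $\xi$ generates $T_\F$, then $t_E$ is the order of
$\xi(t\circ f)$ along $E$. There are three cases.

\begin{enumerate}
\item \emph{$E$ is not invariant.} The structure has no pole along $E$. Hence $c$ is
regular singular and $m$ divides $\mu$. Thus
\[
6t_E-\delta_E\ge6(\mu-1)\ge\mu(6-6/m)\ge\mu w_c .
\]

\item \emph{$E$ is invariant and $c$ is regular singular.} Then $\delta_E=1$, and
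$t_E\ge\mu$ because $\xi$ is tangent to $E$. Thus $6t_E-\delta_E\ge5\mu\ge\mu w_c$.

\item \emph{$E$ is invariant and $c$ has slope $s>0$.} Choose coordinates at a general
point of $E$ with $E=\{x=0\}$ and $\xi=\partial_y$. Let $Q(t)$ be the exponential factor
of the equation at $c$. It is a polynomial in $t^{-1/2}$ with a pole of order $s$. On each
transversal $\{y=\mathrm{const}\}$, the pull-back of $\mathcal R$ is meromorphically
equivalent to the equation defined by $q(x)$. It follows that $o(E)=2+2\mu s$, and that
the polar part in $x$ of $Q(t\circ f)$ does not depend on $y$. Hence
$Q'(t\circ f)\,\partial_y(t\circ f)$ is bounded. We get
$t_E\ge\mu+\lceil\mu s\rceil$ and $\delta_E=1+\lceil\mu s\rceil$, so
\[
6t_E-\delta_E\ge6\mu+4\lceil\mu s\rceil\ge\mu w_c .
\]
\end{enumerate}

This proves \eqref{E:T}. Consequently $6K_\F-\Delta$ is the sum of an effective divisor
and of $f^*(6K_C+\sum w_c\,c)$. It is pseudo-effective by Lemma \ref{L:weights}. \qed

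\section{Curves in Quotients of Polydisks}\label{S:curves}

In this section we prove Theorem \ref{T:curve}. We give $\HH$ the metric of curvature
$-1$ and denote its area form by $\omega$. We normalize $dd^c$ as the ordinary Laplacian,
so that $dd^c\log|s|=2\pi\delta_0$.

\subsection{The behaviour at a puncture}

\begin{lemma}\label{L:constant}
Let $z$ be a holomorphic map from the universal covering of a smooth quasi-projective
curve to $\HH$, equivariant for a representation in $\PSL(2,\R)$. If the representation
fixes a point of $\PP^1$, then $z$ is constant.
\end{lemma}
\begin{proof}
The representation fixes a point of $\HH$ or of $\partial\HH$. Accordingly $\omega$ has
the invariant primitive $(\cosh r-1)d\theta$, in polar coordinates, or $dx/y$. Both have
norm at most one. By the Schwarz lemma, the images of small circles around the punctures
have length tending to zero. Stokes' theorem gives $\int z^*\omega=0$.
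\end{proof}

Consider an arithmetic system on $B\setminus\Sigma$. Let $p\in\Sigma$, let $s$ be a
coordinate at $p$, fix a branch of $z=(z_1,\dots,z_n)$ near $p$, and let $g$ be the
corresponding positive loop around $p$.

\begin{lemma}\label{L:local}
One of the following holds.
\begin{enumerate}
\item[(e)] All the $\rho_\tau(g)$ have the same finite order $m\ge1$. There are points
$o_j\in\HH$ and positive multiples $a_j$ of $2\pi/m$ such that $\rho_j(g)$ is the rotation
of angle $a_j$ around $o_j$. In a disk coordinate $w_j$ centered at $o_j$, the map $z_j$
is $s^{a_j/2\pi}$ times a unit.
\item[(p)] All the $\rho_\tau(g)$ are parabolic. If the fixed point $o_j$ of $\rho_j(g)$
is put at infinity, then $\rho_j(g)$ is the translation by some $a_j>0$, and
$z_j-\frac{a_j}{2\pi i}\log s$ is holomorphic at $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Small circles around $p$ have short images, so no $\rho_j(g)$ is hyperbolic. All the
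conjugates of $t_g$ therefore lie in $[0,4]$. By Kronecker's theorem $\rho_\tau(g)$ has
finite order or is parabolic, and its type does not depend on $\tau$.

If $m=1$, then $z_j$ extends across $p$ and we take $o_j=z_j(p)$. If $m>1$, we apply
Riemann's extension theorem to the bounded single-valued function $w_j^m$. If $\rho_j(g)$
is the translation by $a_j$, we apply it to $\exp(2\pi iz_j/|a_j|)$.
\end{proof}

We attach to $p$ numbers $\alpha_j=\alpha_j(p)$ and functions $H_j$ on $\HH$:
\[
\begin{array}{lll}
\alpha_j=a_j, & H_j(x)=a_j\cosh\dist(x,o_j) & \text{in case (e)},\\[2pt]
\alpha_j=0, & H_j(x)=a_j/\operatorname{Im}x & \text{in case (p)}.
\end{array}
\]
In both cases $\log H_j$ is $1$-Lipschitz, and $H_j(z_j(s))$ tends to $\alpha_j$ as
$s\to0$.

The metric induced by $z_j$ has cone angle $\alpha_j$ at $p$. By the Gauss--Bonnet formula,
\begin{equation}\label{E:GB}
2\pi b_j=\int_{B\setminus\Sigma}z_j^*\omega+\sum_{p\in\Sigma}\alpha_j(p).
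\end{equation}
In particular $b_j>0$.

\subsection{Separating the fixed points}
The fundamental group acts on $\HH^n$. A {\bf marking} is the datum $(g,H_1,\dots,H_n)$
obtained from some puncture and some branch of $z$. Its {\bf center} is
$o=(o_1,\dots,o_n)$, a point of $\HH^n$ or of $(\partial\HH)^n$. The fundamental group
permutes the markings. Set
\[
G=\Bigl(\prod_{l=1}^6l^{\,7-l}\Bigr)^{1/21}=24883200^{1/21}=2.2500\ldots,
\qquad\text{so that}\quad 2\pi G<10\sqrt2 .
\]

\begin{lemma}\label{L:gap}
Let $(g,H_j)$ and $(g',H'_j)$ be markings with distinct centers. Suppose that the image of
each of $g,g'$ is parabolic or has order at least $7$. Then for all $x\in\HH^n$
\[
\prod_{j=1}^nH_j(x_j)H'_j(x_j)\ \ge\ G^{-2n}.
\]
\end{lemma}
\begin{proof}
The commutator of two elements of $\PSL(2,\C)$ has a well-defined trace. By the Fricke
identities it is a polynomial with rational coefficients in squares of traces. Hence there
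are $\kappa_l\in K$ such that
\[
\tau(\kappa_l)=\tr\,[\rho_\tau(g)^l,\rho_\tau(g')^l]-2\qquad\text{for all }\tau .
\]
They are algebraic integers, since $(\kappa_l+2)^2$ is one. Moreover $\kappa_l$ vanishes
only if the two transformations have a common fixed point in $\PP^1$. Looking at a factor
with $o_j\ne o'_j$, we see that $\kappa_l\ne0$ for $1\le l\le6$. Thus
\[
\Pi=\prod_{l=1}^6\kappa_l^{\,7-l}
\]
is a non-zero integer of $K$. The exponents in this product add up to $21$.

For rotations of angles $a,a'$ of the sphere whose axes make an angle $\delta$, and for
rotations of $\HH$ whose centers are at distance $\delta$, the classical formulas for
$|\tr[\,\cdot\,,\cdot\,]-2|$ are respectively
\begin{equation}\label{E:comm}
4\sin^2\frac a2\,\sin^2\frac{a'}2\,\sin^2\delta
\qquad\text{and}\qquad
4\sin^2\frac a2\,\sin^2\frac{a'}2\,\sinh^2\delta .
\end{equation}

Suppose that $\rho_\tau$ takes values in $\PSU(2)$. Let $a,a'$ be the angles of
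$\rho_\tau(g),\rho_\tau(g')$, and put $\zeta=e^{ia}$ and $\zeta'=e^{ia'}$. Then
$|\tau(\kappa_l)|\le\frac14|1-\zeta^l|^2\,|1-\zeta'^{\,l}|^2$. The product
$\prod_{l=1}^6|1-\zeta^l|^{7-l}$ is the modulus of the Vandermonde determinant of
$1,\zeta,\dots,\zeta^6$. By Hadamard's inequality it is at most $7^{7/2}$. Therefore
\[
|\tau(\Pi)|\le7^{14}/4^{21}=(49/64)^7<1 .
\]

Now let $\tau$ be the embedding which corresponds to $\rho_j$, and suppose that both
markings are elliptic. If $r,r'$ are the distances from $x_j$ to $o_j,o'_j$, then
$\sinh\delta\le\sinh(r+r')\le2\cosh r\cosh r'$. Formula \eqref{E:comm} gives
\[
|\tau(\kappa_l)|\le l^4H_j(x_j)^2H'_j(x_j)^2 .
\]
This inequality between two isometries extends to the parabolic case by continuity.
Indeed, as $Y\to\infty$, the rotation of angle $2a/Y$ around $iY$ tends to the translation
by $a$, and $(2a/Y)\cosh\dist(x,iY)$ tends to $a/\operatorname{Im}x$.

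Multiplying over all the embeddings, we obtain
\[
1\le|\mathrm N_{K/\mathbb Q}(\Pi)|\le
\prod_{j=1}^n\bigl(G^4H_j(x_j)^2H'_j(x_j)^2\bigr)^{21}. \qedhere
\]
\end{proof}

\subsection{An area estimate: Proof of Theorem \ref{T:curve}}
Fix positive numbers $c_1,\dots,c_n$ with product $1$, and fix $0<t<n/G$. Put
$\Omega=\sum c_j\,z_j^*\omega$ and
\[
t_p=t-\sum_jc_j\alpha_j(p)\qquad(p\in\Sigma).
\]
Call a puncture $p$, and its markings, {\bf thin} if $t_p>0$. We will prove that
\begin{equation}\label{E:area}
\int_{B\setminus\Sigma}\Omega\ \ge\ \sum_{p\ \mathrm{thin}}t_p .
\end{equation}

This suffices. By \eqref{E:GB} and \eqref{E:area} we have $2\pi\sum c_jb_j\ge kt$. Taking
$c_j=(b_1\cdots b_n)^{1/n}/b_j$ and letting $t$ tend to $n/G$ gives
$k\le2\pi G\,(b_1\cdots b_n)^{1/n}$.

\medskip
\noindent{\bf Disjoint neighborhoods of the centers.}
Some $c_j$ is at least $1$, so at a thin puncture some $\alpha_j$ is small. More
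precisely, the inequality of arithmetic and geometric means gives
$\min_j\alpha_j<1/G<\pi/3$. The local monodromy is therefore parabolic or of order at
least $7$, and Lemma \ref{L:gap} applies to thin markings.

For each center $o$ of a thin marking, let $V_o$ be the union, over the thin markings with
center $o$, of the non-empty open sets
\[
\Bigl\{x\in\HH^n:\ \sum_jc_jH_j(x_j)<t\Bigr\}.
\]
On such a set $\prod H_j<(t/n)^n$. Since $t/n<1/G$ and the functions $\log H_j$ are
$1$-Lipschitz, Lemma \ref{L:gap} shows that
\begin{equation}\label{E:disjoint}
\text{every point of $\HH^n$ has a neighborhood meeting at most one $V_o$.}
\end{equation}
By Lemma \ref{L:constant} the fundamental group does not fix $o$. Hence $V_o\ne\HH^n$.

\medskip
\noindent{\bf Construction of a potential.}
Fix a center $o$. On the $j$-th factor define a function $u_j<0$, and define a convex
increasing function $\varphi$ on $(-\infty,0)$, by
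\[
\begin{array}{lll}
u_j=\log|w_j|, & \varphi(u)=-\log(1-e^{2u}) & \text{in case (e)},\\[2pt]
u_j=-\operatorname{Im}x_j, & \varphi(u)=-\log(-u) & \text{in case (p)}.
\end{array}
\]
A direct computation shows that $\varphi(u_j)$ is smooth, that
$dd^c\varphi(u_j)=\omega$, and that
\begin{equation}\label{E:H}
H_j=\alpha_j+a_j\,\varphi'(u_j)
\end{equation}
for every marking with center $o$. Let $\Phi_o=\sum c_j\varphi(u_j)$. It is a convex
function of $u=(u_1,\dots,u_n)$.

Suppose that $o$ is the center of a thin marking. For $x\in\HH^n\setminus V_o$, let $A_x$
be the affine function of $u$ which is tangent to $\Phi_o$ at $u(x)$. When
$u_j(x)=-\infty$, its $j$-th summand is understood to be zero. The slopes of $A_x$ are the
non-negative numbers $c_j\varphi'(u_j(x))$. Set
\[
\Psi_o=\sup_{x\notin V_o}A_x .
\]
This function is convex and non-decreasing in each $u_j$, so it defines a plurisubharmonic
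function on $\HH^n$. We have $\Psi_o\le\Phi_o$, with equality outside $V_o$.

Take a marking with center $o$ which comes from a thin puncture $p$, and let
$a=(a_1,\dots,a_n)$. By \eqref{E:H}, the derivative of $A_x$ in the direction $a$ is
$\sum c_j(H_j(x_j)-\alpha_j)$. This is at least $t_p$ when $x\notin V_o$. Hence
\begin{equation}\label{E:slope}
\Psi_o(u-\lambda a)\le\Psi_o(u)-\lambda\,t_p\qquad\text{for }\lambda\ge0 .
\end{equation}

The difference $\Psi_o-\Phi_o$ does not depend on the coordinates chosen at $o$, because a
different choice only rescales the $u_j$ and adds a constant to $\Phi_o$. Therefore
\[
\psi=\sum_o(\Psi_o-\Phi_o)\circ z
\]
is a single-valued function on $B\setminus\Sigma$. By \eqref{E:disjoint} the sum has
locally at most one non-zero term. It follows that $\psi\le0$ and $dd^c\psi+\Omega\ge0$.

\medskip
\noindent{\bf The mass at the punctures.}
Let $p$ be any puncture, and let $o$ be the center given by a branch of $z$. By Lemma
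\ref{L:local},
\begin{equation}\label{E:u}
u_j(z_j(s))=\frac{a_j}{2\pi}\log|s|+O(1).
\end{equation}
Thus $\Phi_o\circ z$ is a potential for $\Omega$ near $p$ which is bounded above and is
$O(\log|\log|s||)$. Its Laplacian has no mass at $p$. The subharmonic function
$\psi+\Phi_o\circ z$ is bounded above, so it extends across $p$. It follows that
$dd^c\psi+\Omega$ is a positive measure on the compact surface $B$, with total mass
$\int\Omega$.

If $p$ is thin, then $z(s)\in V_o$ for small $s$, so $\psi+\Phi_o\circ z=\Psi_o\circ z$.
By \eqref{E:slope}, \eqref{E:u} and the monotonicity of $\Psi_o$,
\[
\Psi_o(z(s))\le\frac{t_p}{2\pi}\log|s|+O(1).
\]
The measure $dd^c\psi+\Omega$ therefore has mass at least $t_p$ at $p$. This proves
\eqref{E:area}. \qed

\section{Foliations with Arithmetic Monodromy}\label{S:proofs}

\subsection{The arithmetic system of the foliation}
Suppose that $\F$ is not the pull-back of a Riccati foliation. Then case (3) of Theorem
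\ref{T:LPT} holds, for some map $f$ to $\HH^N/\Lambda$. The singularities are regular, so
$\Delta$ is reduced. The monodromy $\rho$ is defined on $U=X\setminus\Delta$, and it is
Zariski dense by Lemma \ref{L:basic}. In particular none of the $N$ coordinates of $f$ is
constant. Since $f$ is algebraic and $\F$ has no rational first integral, some coordinate
of $f$ is not constant along the leaves.

Let $K\subset L$ be the field generated by the squares of the traces of the monodromy.
Extend each embedding of $K$ to $L$, making sure that the coordinate just mentioned is
among those selected. The corresponding tautological representations and coordinates form
an arithmetic system. Its maps $z_1,\dots,z_n$ extend to the universal covering of $U$ by
Riemann's extension theorem.

\begin{lemma}\label{L:contract}
Let $x$ be a local equation of a component $E$ of $\Delta$ at a general point. In a
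suitable disk or half-plane coordinate, $z_j$ is either $x^\theta$ times a unit, with
$\theta>0$, or the sum of a non-zero multiple of $\log x$ and of a holomorphic function.
\end{lemma}
\begin{proof}
If the local monodromy around $E$ is non-trivial, the proof of Lemma \ref{L:local} applies
without change. If it is trivial, then $z_j$ extends across $E$, and we must show that it
is constant on $E$.

Let $E^\circ\subset E$ be the set of points at which $\Delta$ and $\F$ are smooth. Near
such a point, the developing map is a single-valued function of a transverse coordinate.
It is meromorphic, because the singularity is regular. Its value on $E^\circ$ is locally
constant, so the image of $\pi_1(E^\circ)$ under $\rho$ fixes a point of $\PP^1$. The same
holds for the Galois conjugate $\rho_j$, and Lemma \ref{L:constant} applies.
\end{proof}

\begin{lemma}\label{L:one}
At most one of the maps $z_j$ is constant along the leaves of $\F$. If one of them is,
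then $n\ge2$.
\end{lemma}
\begin{proof}
Suppose that $z_j$ is constant along the leaves. By Lemma \ref{L:contract} its Schwarzian
derivatives are meromorphic outside a finite set, so $z_j$ is the developing map of a
singular transversely projective structure for $\F$. By uniqueness, $\rho_j$ is conjugate
to $\rho$. This determines the embedding of $K$, because $K$ is generated by squares of
traces. The last assertion follows from our choice of the system.
\end{proof}

\subsection{Restriction to a curve}
Let $B$ be a general member of a very ample linear system on $X$. Put
$\Sigma=B\cap\Delta$, so that $k=\Delta\cdot B$. By the Lefschetz theorem,
$\pi_1(B\setminus\Sigma)$ surjects onto $\pi_1(U)$. The restrictions of the $z_j$ are thus
non-constant, and we obtain an arithmetic system on $B\setminus\Sigma$.

\begin{lemma}\label{L:b}
If $z_j$ is not constant along the leaves, then $b_j\le K_\F\cdot B$. If it is constant
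along the leaves, then $b_j\le k-N_\F\cdot B$.
\end{lemma}
\begin{proof}
In the first case, send a vector $\xi\in T_\F|_B$ to the vector $\eta\in T_B$ such that
$dz_j(\eta)=dz_j(\xi)$. This does not depend on the branch of $z_j$. It defines a
meromorphic map of line bundles
\[
T_\F|_B\dashrightarrow T_B(-\Sigma),
\]
which is not identically zero since $B$ is general. It is holomorphic at the points of
$\Sigma$. Indeed, by Lemma \ref{L:contract}, $dz_j$ is proportional there to $dx/x$ plus a
holomorphic form, while $\xi$ is tangent to $\{x=0\}$. Elsewhere its poles are bounded by
the critical divisor of $z_j|_B$. Comparing degrees gives
$-K_\F\cdot B\le-\deg K_B-k+r_j=-b_j$.

In the second case, every tangency of $\F$ with $B$ is a critical point of $z_j|_B$, with
at least the same multiplicity. There are $N_\F\cdot B+\deg K_B$ tangencies
\cite[Chapter 2]{Brunella}. None of them lies in $\Sigma$, because $B$ is transverse to the
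invariant curve $\Delta$. Hence $r_j\ge N_\F\cdot B+\deg K_B$.
\end{proof}

\subsection{Proof of Theorem \ref{T:surface}(2)}
Put $\kappa=K_\F\cdot B$. If no $z_j$ is constant along the leaves, Theorem \ref{T:curve}
and Lemma \ref{L:b} give $k\le15\kappa$.

Otherwise, by Lemma \ref{L:one}, we may assume that $z_1$ is the only such map and that
$n\ge2$. Then
\[
k\le10\sqrt2\;b_1^{1/n}\kappa^{1-1/n}
\le10\sqrt2\,\max\bigl(\kappa,\sqrt{b_1\kappa}\bigr)\le\frac{b_1+200\kappa}{2}.
\]
Since $b_1\le k-N_\F\cdot B$, we obtain $k\le200\kappa-N_\F\cdot B$.

Which of the two cases occurs does not depend on $B$. On a surface, a divisor with
non-negative degree on every very ample class is pseudo-effective. \qed

\subsection{Proof of Theorem \ref{T:plane}}
On $\PP^2$ we have $K_\F=\mathcal O(d-1)$ and $N_\F=\mathcal O(d+2)$. Foliations of degree
at most one are defined by closed rational forms, so $d\ge2$. Theorem \ref{T:surface} gives
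\[
\deg\Delta\le\max\bigl(15(d-1),\ 200(d-1)-(d+2)\bigr)=199\,d-202 .
\]
The three bounds follow from the definition of $\Delta$, Lemma \ref{L:normal} and
\eqref{E:ecc}. \qed

\section{Applications and Examples}

\subsection{Effective integration: Proof of Corollary \ref{C:effective}}
Let $h$ be a developing map, and let $q$ be its Schwarzian derivative with respect to $y$.
Then $q$ is rational, and \eqref{E:schwarz} follows from $h_x+vh_y=0$. Conversely, every
rational solution of \eqref{E:schwarz} defines a transversely projective structure
\cite{Casale,CC}.

In general coordinates no vertical line is invariant, and neither is the line at infinity.
Along an invariant curve $E$, the function $q$ has a pole of order $o(E)$. Its other poles
in $\C^2$ are double and lie on the tangency curve of $\F$ with the vertical lines, which
has degree at most $d+1$. The change of coordinates $(1/x,y/x)$ shows that $q$ vanishes on
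the line at infinity. Hence
\[
\deg q\le2\deg\Delta+2(d+1)<400\,d .
\]

Consider the foliations of degree $d$ for which, in some affine coordinates,
\eqref{E:schwarz} has a solution of degree less than $400\,d$. They form a constructible set
of transversely projective foliations, which contains all those of Theorem \ref{T:plane}.
The general member of each component of its Zariski closure is therefore transversely
projective. By \cite{PS}, if the very general member of an irreducible family is
transversely projective, then every member is. \qed

\subsection{Finiteness: Proof of Corollary \ref{C:finite}}
Complements of plane curves of bounded degree have finitely many topological types. By
Theorem \ref{T:plane}, there are thus finitely many possibilities for the group
$\pi=\pi_1(\PP^2\setminus\Delta)$. The variety $\mathrm{Hom}(\pi,\PSL(2,\C))$ contains only
finitely many open conjugacy classes. It therefore suffices to prove that the class of the
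monodromy $\rho$ is open. Recall that $\rho$ is Zariski dense.

If its class is not open, then $\rho$ lies on an irreducible curve $Z$ of representations
along which the square of some trace is not constant. All but countably many $\rho'\in Z$
are Zariski dense and have a transcendental trace.

Let $V\subset\PP^2\setminus\Delta$ be a Zariski open set over which $P$ is trivial. Over
$V$ the representation $\rho$ lifts to $\mathrm{SL}(2,\C)$. So does every $\rho'\in Z$,
because the obstruction to lifting is locally constant. By Theorem \ref{T:LPT}(b), each of
uncountably many $\rho'\in Z$ is trivial on the general fiber of some map from $V$ to a
curve, and we may take this fiber to be connected.

The group $\pi_1(V)$ has only countably many finitely generated subgroups. Hence the group
of one such fiber is killed by infinitely many points of $Z$, and so by $\rho$. Over a
smaller open set, $\rho$ then comes from a curve. A flat $\PP^1$-bundle with regular
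singularities is birationally determined by its monodromy \cite{Deligne}. Thus $\F$ is the
pull-back of a Riccati foliation, contrary to the hypothesis. \qed

\subsection{Some Examples}

\begin{example}[Linear growth]\label{Ex:linear}
The Hilbert modular foliation $\mathcal H_2$ of \cite{MP} has degree $2$ and a reduced polar
divisor of degree $6$, see \cite[\S4.3]{LP}. Its pull-back by a general endomorphism of
$\PP^2$ of algebraic degree $e$ has degree $d=4e-2$ and is not transversely affine. The
preimage of the polar curve is reduced, has degree $6e$, and lies in the new polar divisor.
The eccentricity is therefore at least $2e=(d+2)/2$.
\end{example}

\begin{example}[Transversely affine foliations]\label{Ex:legendre}
Invariant curves of unbounded degree are known to arise from hypergeometric equations
\cite{MO,CLP}. For $m\ge1$, the substitution $y=u'/u$ turns Legendre's equation into the
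foliation of degree four
\[
(1-x^2)(dy+y^2dx)+\bigl(m(m+1)-2xy\bigr)dx=0 .
\]
In terms of the Legendre functions $P_m$ and $Q_m$, it has the first integral
\[
h=\frac{yQ_m-Q_m'}{yP_m-P_m'}=\frac12\log\frac{1+x}{1-x}+(\text{a rational function}).
\]
Thus $dh$ is a closed rational form, and the general leaf is transcendental. The function
$h$ has a pole along the irreducible invariant curve $\{yP_m=P'_m\}$, of degree $m+1$.

The Schwarzian derivatives of $e^h$ are meromorphic, so $e^h$ is the developing map of a
singular transversely projective structure. This structure is irregular along the above
curve. By \eqref{E:ecc}, its normal form has eccentricity at least $m-5$.
\end{example}

\end{document}
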